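\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\rm{(\roman*)},leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Cross sections and the optical potential]{Determination of the optical potential by the scattering cross sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nuclear optical model $H=-\Delta+V-iW$ on $L^2(\R^3)$, with $W\ge0$ and $V,W$ exponentially decaying. Experiments measure cross sections, not the phase of the scattering amplitude. We prove that the differential and total cross sections, on arbitrarily small open sets of energies and directions, determine $V-iW$ up to a translation, provided that the scattering length is finite and has a non-zero real part. No symmetry, smallness or reference scatterer is needed. The differential cross section alone suffices for real potentials under the same condition, and for generic absorbing potentials. Among compactly supported absorbing potentials it always leaves at most two possibilities. We also show that it determines every smooth sound-soft obstacle up to a translation.
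\end{abstract}

\maketitle

\section{Introduction}

A detector placed far from a target counts particles. It records how many are deflected in a given direction and how many are removed from the beam, but not the phase of the scattered wave. What is learnt about the target has to be inferred from these counting rates, the cross sections.

This is how the interaction between a neutron and a nucleus is obtained in practice. In the optical model of Feshbach, Porter and Weisskopf \cite{FPW}, the neutron evolves according to the dissipative operator
\begin{equation}\label{eq:H}
H=-\Delta+q,\qquad q=V-iW,\qquad W\ge0,
\end{equation}
on $L^2(\R^3)$, where $W$ accounts for absorption. The scattering matrices of this model are studied by Faupin and Nicoleau in \cite{FN}. At energy $k^2$, the scattering matrix is $I+2ikf$, where $f$ is the integral operator on the sphere whose kernel is the scattering amplitude $f(k;\theta,\omega)$. The functions $V$ and $W$ are adjusted so as to reproduce the differential cross section $|f|^2$ and the total cross section. We ask whether these data determine them.

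If $f$ itself is known, then $q$ is obtained from the high energy limit, and for exponentially decaying real potentials one energy is enough \cite{No94}. Without the phase, the best one can hope for is uniqueness up to a translation of $q$. In the Born approximation even this fails. There one only knows $|\hat q|$, which does not distinguish $V$ from $-V$, nor $V_1*V_2$ from $V_1*V_2(-\,\cdot)$. A positive answer must therefore come from multiple scattering.

The question is an old one; see \cite[Chapter X]{CS}. Newton \cite{Ne} and Martin \cite{Ma} regarded the unitarity of the scattering matrix as an equation for the phase. For central real interactions, they showed that it determines $f$ up to $f\mapsto-\bar f$ if the cross section is small and nearly isotropic. Further ambiguities occur in general \cite{Cr}, and they can be limited using analyticity in the angle or in the energy \cite{IM,BM}. More recent uniqueness theorems need no symmetry, but they use other data: the modulus of the wave at finite distance \cite{Kl}, cross sections measured in the presence of known reference scatterers \cite{No16,NS}, or coherent superpositions of incident waves \cite{XZZ}. For obstacles, the problem with far-field moduli as data is considered in \cite{KR}, and uniqueness is known for strictly convex bodies from the high frequency limit \cite{Maj} and for small balls \cite{LZ}. To our knowledge, uniqueness from the ordinary cross sections of the target alone has not been established for general potentials, real or absorbing, nor for general obstacles.

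We prove it here for all obstacles, and for all exponentially decaying potentials whose scattering length is finite and has a non-zero real part. The proof has three steps. At low energy we follow the idea of Newton and Martin, but we replace unitarity by an identity between the amplitudes at $k$ and $-k$, which remains true in the presence of absorption. It determines $f$ up to a factor $e^{i\chi(\theta)-i\chi(\omega)}$ and up to $f\mapsto-\bar f$. The second ambiguity is then excluded by Liouville's theorem. Finally, triple products of amplitudes do not depend on $\chi$, and at high energy they give the triple correlation of $q$. It is classical that triple correlations determine a function up to translation under mild conditions; see \cite{YI}.

Section \ref{sec:results} contains the hypotheses and the results. In Section \ref{sec:basic} we collect the properties of the amplitude that we need. The theorems are proven in Section \ref{sec:proofs}.

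We use the following notation. For $p\in\C^3$ we set $p^2=p\cdot p$ and $e_p(x)=e^{ip\cdot x}$. The bilinear pairing on $\R^3$ is $(\varphi,\psi)=\int\varphi\psi$, and $\hat q(\xi)=(e_{-\xi},q)$. The sphere $S^2$ carries its rotation invariant \emph{probability} measure $d\eta$. Integral operators on $S^2$ are identified with their kernels, and $(F\circ G)(\theta,\omega)=\int F(\theta,\eta)G(\eta,\omega)\,d\eta$. All other operations on kernels are pointwise. The operator with kernel $e^{ik|x-y|}/(4\pi|x-y|)$ is denoted by $G_k$.

\section{Hypotheses and statement of the main results}\label{sec:results}

\subsection{General setting}

For $\gamma>0$, let $\mathcal B_\gamma$ be the Banach space of complex functions $q$ on $\R^3$ such that $e^{\gamma|x|}q\in L^\infty$. Given $q\in\mathcal B_\gamma$, we write $q=\rho^2b$, with $\rho=e^{-\gamma|x|/2}$, and we set
\begin{equation*}
t(k):=b\,(I+\rho G_k\rho\, b)^{-1},\qquad A(k;p,p'):=-\frac1{4\pi}\big(\rho e_{-p},t(k)\rho e_{p'}\big),
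\end{equation*}
for $|\im p|,|\im p'|<\gamma/2$. Equivalently, $A=-(4\pi)^{-1}(e_{-p},q\psi)$, where $\psi$ solves the Lippmann--Schwinger equation $\psi=e_{p'}-G_kq\psi$. The scattering amplitude is
\begin{equation*}
f(k;\theta,\omega):=A(k;k\theta,k\omega),\qquad\theta,\omega\in S^2.
\end{equation*}
For $q=V-iW$ with $W\ge0$, it is defined for all $k>0$ (Proposition \ref{prop:basic}). The differential and total cross sections are
\begin{equation*}
\sigma(k;\theta,\omega):=|f(k;\theta,\omega)|^2,\qquad\sigma^{\rm tot}(k;\omega):=4\pi\int\sigma(k;\eta,\omega)\,d\eta+\frac1k\int W|\psi|^2,
\end{equation*}
where $\psi$ corresponds to $p'=k\omega$. The last term is the absorption cross section. The optical theorem states that
\begin{equation}\label{eq:optical}
\sigma^{\rm tot}(k;\omega)=\frac{4\pi}{k}\im f(k;\omega,\omega).
\end{equation}
Replacing $q$ by $q(\cdot-y)$, $y\in\R^3$, multiplies $A$ by $e^{-i(p-p')\cdot y}$, and hence preserves both cross sections.

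\subsection{Hypotheses}

The first hypothesis is made on all the potentials that we compare. It includes the Woods--Saxon potentials of nuclear physics, spherical or deformed.

\begin{assumption}[Optical potentials]\label{H1}
The function $q=V-iW$, with $V$ and $W$ real, belongs to $\mathcal B_\gamma$ for some $\gamma>0$, and $W\ge0$.
\end{assumption}

We denote by $\mathcal Q_\gamma$ the closed convex subset of $\mathcal B_\gamma$ defined by $W\ge0$. We say that $0$ is \emph{regular} for $q$ if $I+\rho G_0\rho b$ is invertible, that is, if $0$ is neither an eigenvalue nor a resonance of \eqref{eq:H}. In this case $f$ tends to $-a$ as $k\to0$, where $a:=-A(0;0,0)$ is the \emph{scattering length}.

\begin{assumption}[Scattering length]\label{H2}
The energy $0$ is regular for $q$, and $\re a\neq0$.
\end{assumption}

Let $q\ne0$ satisfy Hypothesis \ref{H1}. Proposition \ref{prop:zero} shows that Hypothesis \ref{H2} holds whenever $V\ge0$, and that in all cases it holds for $gV-iW$, for every real coupling constant $g$ outside a discrete set.

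\subsection{Main results}

Objects attached to a potential $q_j$ carry the index $j$. We say that $q_1$ and $q_2$ have \emph{the same differential cross section} if $\sigma_1=\sigma_2$ on some non-empty open subset of $(0,\infty)\times S^2\times S^2$, and \emph{the same total cross section} if $\sigma_1^{\rm tot}=\sigma_2^{\rm tot}$ on some non-empty open subset of $(0,\infty)\times S^2$.

\begin{theorem}\label{thm:main}
Suppose that $q_1$ and $q_2$ satisfy Hypothesis \ref{H1} and that $q_1$ satisfies Hypothesis \ref{H2}. If $q_1$ and $q_2$ have the same differential and total cross sections, then there exists $y\in\R^3$ such that
\begin{equation*}
V_2=V_1(\cdot-y),\qquad W_2=W_1(\cdot-y).
\end{equation*}
If $W_1=0$, or if $q_1$ and $q_2$ are both radial, the assumption on the total cross sections can be omitted.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Nothing is assumed about $q_2$ at zero energy.
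\item The amplitude of $V(-\,\cdot)$ is $f(k;\omega,\theta)$. Hence a real potential satisfying Hypotheses \ref{H1} and \ref{H2} obeys the detailed balance relation $\sigma(k;\theta,\omega)=\sigma(k;\omega,\theta)$, on an open set, if and only if it has a centre of symmetry. In the Born approximation every real potential obeys it.
\end{enumerate}
\end{remark}

Our second result concerns absorbing potentials when only elastic scattering is observed.

\begin{theorem}\label{thm:elastic}
\begin{enumerate}
\item For every $\gamma>0$, there is a dense $G_\delta$ subset $\mathcal G$ of $\mathcal Q_\gamma$ with the following property. If $q_1\in\mathcal G$, and if $q_2$ satisfies Hypothesis \ref{H1} and has the same differential cross section as $q_1$, then $q_2$ is a translate of $q_1$.
\item Let $q_1$ be any compactly supported potential satisfying Hypothesis \ref{H1}, with $W_1\neq0$. The compactly supported potentials that satisfy Hypothesis \ref{H1} and have the same differential cross section as $q_1$ form at most two classes modulo translations. The second class, if it exists, has scattering length $-\bar a_1$.
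\end{enumerate}
\end{theorem}

The set $\mathcal G$ is defined by the non-vanishing of a sequence of explicit determinants; see Section \ref{subsec:generic}. We do not know whether Hypothesis \ref{H2} can be removed from Theorem \ref{thm:main}, nor whether the second class in (ii) ever occurs.

\subsection{Application to obstacles}

By an obstacle we mean a non-empty bounded open set $O\subset\R^3$ with smooth boundary and connected exterior. Let $w$ be the outgoing solution of $(\Delta+k^2)w=0$ outside $O$ with $w=-e_{k\omega}$ on $\partial O$. The amplitude is defined by $w(r\theta)=f(k;\theta,\omega)e^{ikr}/r+o(1/r)$ as $r\to\infty$. Here the scattering length is the capacity of $O$, which is positive, so there is no exceptional case.

\begin{theorem}\label{thm:obstacle}
There is an absolute constant $\varepsilon_0>0$ such that two obstacles $O_1$, $O_2$ are translates of each other in each of the following cases:
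\begin{enumerate}
\item $|f_1|=|f_2|$ on $S^2\times S^2$ for one $k>0$ such that $k\,\mathrm{diam}(O_j)\le\varepsilon_0$, $j=1,2$.
\item $|f_1|=|f_2|$ on a non-empty open subset of $(0,\infty)\times S^2\times S^2$.
\end{enumerate}
\end{theorem}

\section{Basic properties}\label{sec:basic}

\subsection{The amplitude as a function of the energy}

For real $k$, we consider the two kernels
\begin{equation*}
F(\theta,\omega):=f(k;\theta,\omega),\qquad\tilde F(\theta,\omega):=A(-k;k\theta,k\omega)=f(-k;-\theta,-\omega).
\end{equation*}
We also use the regularized determinant $D(k):=\det_2(I+\rho G_k\rho b)$. The following facts are standard (see \cite{DZ,Ya}). We indicate their proofs, since our potentials are complex.

\begin{proposition}\label{prop:basic}
Let $q\in\mathcal B_\gamma$.
\begin{enumerate}
\item The family $t(k)$ is meromorphic in $\im k>-\gamma/2$ and symmetric for the bilinear pairing. The amplitude is meromorphic in $|\im k|<\gamma/2$, with values in $C(S^2\times S^2)$, and its Laurent coefficients at $k=0$ are polynomials in $(\theta,\omega)$. If $W\ge0$, then $D(k)\neq0$ for $k>0$, and $f$ is real-analytic on $(0,\infty)\times S^2\times S^2$.
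\item As $k\to+\infty$, $A(k;p,p')=-(4\pi)^{-1}\hat q(p-p')+o(1)$, uniformly in $p,p'\in\R^3$.
\item If $k$ is real and $D(k)D(-k)\neq0$, then
\begin{gather}
F-\tilde F=2ik\,F\circ\tilde F,\label{eq:U}\\
\det(I+2ikF)=e^{-\frac{ik}{2\pi}\int q}\,\frac{D(-k)}{D(k)}.\label{eq:det}
\end{gather}
\item For every $\omega\in S^2$, the functions $D(k)$ and $D(k)f(k;\omega,\omega)$ extend holomorphically to $\im k>-\gamma/4$ and are bounded in $\im k\ge0$. Moreover $D(i\tau)\to1$ as $\tau\to+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The family $\rho G_k\rho$ is holomorphic in $\im k>-\gamma/2$ with values in the Hilbert--Schmidt operators, and it tends to $0$ as $k\to i\infty$. The analytic Fredholm theorem gives the meromorphy. The symmetry follows from $t(k)=(I+b\rho G_k\rho)^{-1}b$, and the statement on the Laurent coefficients from the Taylor expansion of $e_{k\omega}$. Now let $W\ge0$, $k>0$ and $\psi=-G_kq\psi$, with $\rho\psi\in L^2$. Then
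\begin{equation*}
0\le\im\big(\overline{q\psi},G_kq\psi\big)=-\int W|\psi|^2 .
\end{equation*}
So $W\psi=0$, and $\psi$ is an outgoing solution for the real potential $V$. Hence $\psi=0$, by the limiting absorption principle and the absence of positive eigenvalues \cite{Ya}.

(ii) This follows from the high energy estimate $\|\rho G_k\rho\|=O(k^{-1})$, see \cite{Ya}.

(iii) Let $Z:L^2(\R^3)\to L^2(S^2)$ be the Hilbert--Schmidt operator $(Z\varphi)(\eta)=(\rho e_{-k\eta},\varphi)$. Then
\begin{equation*}
F=-\frac1{4\pi}Zt(k)Z^*,\qquad\tilde F=-\frac1{4\pi}Zt(-k)Z^*,\qquad B:=\rho(G_k-G_{-k})\rho=\frac{ik}{2\pi}Z^*Z.
\end{equation*}
The identity $t(k)-t(-k)=-t(k)Bt(-k)$ gives \eqref{eq:U}. From the factorization
\begin{equation*}
I+\rho G_{-k}\rho b=(I-Bt(k))(I+\rho G_k\rho b),
\end{equation*}
we get $D(-k)=\det(I-Bt(k))D(k)e^{\tr(Bb)}$. Since $\det(I-Bt(k))=\det(I+2ikF)$ and $\tr(Bb)=\frac{ik}{2\pi}\int q$, this is \eqref{eq:det}.

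(iv) Let $T_k$ be the operator with kernel $\rho(x)e^{-ik\omega\cdot(x-y)}G_k(x,y)\rho(y)b(y)$. It is holomorphic in $\im k>-\gamma/4$. For $\im k\ge0$, its kernel is dominated by that of $\|b\|_\infty\rho G_0\rho$, so its Hilbert--Schmidt norm $\|T_k\|_2$ is bounded. For real $k$,
\begin{equation*}
D(k)={\det}_2(I+T_k),\qquad f(k;\omega,\omega)=-\frac1{4\pi}\big(\rho,b(I+T_k)^{-1}\rho\big).
\end{equation*}
It remains to recall that $\det_2(I+T)$ and $\det_2(I+T)(I+T)^{-1}$ are entire functions of the Hilbert--Schmidt operator $T$, bounded by $\exp\frac12(1+\|T\|_2^2)$; see \cite[Section XI.6]{DS}.
\end{proof}

We will also use that, for real $k$, the conjugates $\overline{D(k)}$ and $\overline{f(k;\theta,\omega)}$ are the determinant and the amplitude of $\bar q$ at $-k$.

\subsection{Zero energy}

Let $h$ be harmonic with $\rho h\in L^2$, and let $\psi=h-G_0q\psi$ with $\rho\psi\in L^2$. Since $\Delta(\psi-h)=q\psi$, an integration by parts gives
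\begin{equation}\label{eq:energy}
(\bar h,q\psi)=\int|\nabla(\psi-h)|^2+\int(V-iW)|\psi|^2 .
\end{equation}
We recall that an $H^1_{\rm loc}$ solution of $(-\Delta+V)\psi=0$ on $\R^3$, with $V$ real and bounded, is zero if it vanishes on a set of positive measure \cite{FG}. Therefore
\begin{equation}\label{eq:ucp}
W\neq0\ \text{ and }\ \int W|\psi|^2=0\quad\Longrightarrow\quad\psi=0\ \text{ and }\ h=0 .
\end{equation}

\begin{proposition}\label{prop:zero}
Suppose that $q\neq0$ satisfies Hypothesis \ref{H1}.
\begin{enumerate}
\item If $W\neq0$, then $0$ is regular and $\im a<0$. If in addition $q$ has compact support, then $\im A(0;p,\bar p)>0$ for all $p\in\C^3$ with $p^2=0$.
\item If $V\ge0$, then Hypothesis \ref{H2} holds.
\item Hypothesis \ref{H2} holds for $gV-iW$, for all $g\in\R$ outside a discrete set.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take the imaginary part of \eqref{eq:energy} with $h=0$, $h=1$ and $h=e_{\bar p}$, and use \eqref{eq:ucp}. For (ii), take the real part with $h=0$ and $h=1$. In the second case, $\re a=0$ would force $\psi=1$, and hence $q=0$.

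To prove (iii), note that $0$ is regular for $g=0$. It is therefore regular for $g\in\C$ outside a discrete set, and the scattering length $a(g)$ is meromorphic. The meromorphic function $a(g)+\overline{a(\bar g)}$ is not identically zero. This follows from (ii) at $g=0$ if $W\neq0$. If $W=0$, it follows from $4\pi a(g)=g\int V-g^2(V,G_0V)+O(g^3)$.
\end{proof}

\subsection{Potentials with the same differential cross section}

Let $(F,\tilde F)$ be any pair of kernels satisfying \eqref{eq:U}, with $F$ nowhere zero, and let $X:=(F\circ\tilde F)/F$. Then
\begin{equation}\label{eq:X}
\tilde F/F=1-2ikX,\qquad|\tilde F/F|^2=1+4k\im X+4k^2|X|^2 .
\end{equation}
Hence, if $k\ne0$ and two such pairs satisfy $|F_1|=|F_2|$ and $|\tilde F_1|=|\tilde F_2|$, then
\begin{equation}\label{eq:ImX}
\im(X_2-X_1)=-k\big(|X_2|^2-|X_1|^2\big).
\end{equation}
Writing $F_2=e^{i\phi}F_1$ and $\tilde F_2=e^{i\tilde\phi}\tilde F_1$, we also have that
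\begin{gather}
e^{i(\tilde\phi-\phi)}-1=-\frac{2ik(X_2-X_1)}{1-2ikX_1},\label{eq:kappa}\\
(X_2-X_1)(\theta,\omega)=\int w\,(e^{i\Theta}-1)\,d\eta,\label{eq:diff}
\end{gather}
where
\begin{equation*}
w:=\frac{F_1(\theta,\eta)\tilde F_1(\eta,\omega)}{F_1(\theta,\omega)},\qquad\Theta:=\phi(\theta,\eta)+\tilde\phi(\eta,\omega)-\phi(\theta,\omega).
\end{equation*}

Two operations on pairs $(F,\tilde F)$ preserve \eqref{eq:U}, the two moduli, and $\im F(\omega,\omega)$. A \emph{gauge transformation} multiplies both kernels by $e^{i\chi(\theta)-i\chi(\omega)}$, with $\chi$ real. The \emph{conjugation} replaces the pair by $(-\overline F,-\overline{\tilde F})$. We write $F_1\sim F_2$ if the cyclic products
\begin{equation}\label{eq:cyclic}
F(\theta_1,\theta_2)F(\theta_2,\theta_3)\cdots F(\theta_n,\theta_1),\qquad n\ge1,
\end{equation}
are the same for $F_1$ and $F_2$. These products are invariant under gauge transformations.

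\begin{proposition}\label{prop:same}
Suppose that $q_1$ and $q_2$ satisfy Hypothesis \ref{H1} and have the same differential cross section. Suppose that $0$ is regular for $q_1$ and that $c_1:=-a_1\neq0$.
\begin{enumerate}
\item We have $|f_1|=|f_2|$ on $S^2\times S^2$ for all real $k$ that are not poles.
\item The amplitude $f_2$ is holomorphic at $k=0$, and $f_2(0;\cdot,\cdot)$ is a constant $c_2\in\{c_1,-\bar c_1\}$.
\item $W_2=0$ if and only if $W_1=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The equality holds for all $k>0$ and all directions by real-analyticity. It extends to negative $k$ because $f_j(k)\overline{f_j(\bar k)}$ is meromorphic in a strip.

(ii) By (i), $f_2$ has no pole at $0$, and $f_2(0;\cdot,\cdot)$ is a polynomial of constant modulus $|c_1|$. A polynomial $P$ of constant modulus on $S^2$ is constant. Indeed, let $h$ be its harmonic component of highest degree $d$. The irreducible polynomial $x\cdot x$ divides neither $h$ nor $\bar h$, so it does not divide $h\bar h$. Thus $|P|^2$ has a non-zero harmonic component of degree $2d$, which forces $d=0$. Applying this in each variable, we see that $f_2(0;\cdot,\cdot)$ is a constant $c_2$ with $|c_2|=|c_1|$. Since $X_j\to c_j$ as $k\to0$, \eqref{eq:ImX} gives $\im c_2=\im c_1$.

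(iii) If $W_j\ne0$, then $\im c_j>0$ by Proposition \ref{prop:zero}. If $W_j=0$, then $\overline{f_j(k)}=f_j(-k)$, so $c_j$ is real.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

The three steps described in the introduction are the content of the next three lemmas.

\begin{lemma}\label{lem:phase}
Let $c\in\C$ with $\re c\neq0$. There exists $\varepsilon>0$ such that the following holds. Let $0<k\le\varepsilon$, and let $(F_j,\tilde F_j)$, $j=1,2$, be pairs of continuous kernels satisfying \eqref{eq:U} and
\begin{equation*}
\|F_j-c\|_\infty\le\varepsilon,\qquad\|\tilde F_j-c\|_\infty\le\varepsilon,\qquad|F_1|=|F_2|,\qquad|\tilde F_1|=|\tilde F_2|.
\end{equation*}
Suppose either that $\im F_1(\omega,\omega)=\im F_2(\omega,\omega)$ for all $\omega$, or that the four kernels depend only on $\theta\cdot\omega$. Then the two pairs differ by a gauge transformation.
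\end{lemma}

\begin{proof}
All the estimates below are uniform, with constants depending only on $c$. We have $F_2=e^{i\phi}F_1$ and $\tilde F_2=e^{i\tilde\phi}\tilde F_1$, with $\phi$ and $\tilde\phi$ real, continuous and $O(\varepsilon)$. Apply to the second pair the gauge transformation given by $\chi(\theta)=-\int\phi(\theta,\eta)\,d\eta$. After this,
\begin{equation*}
\mu:=\int\phi(\theta,\eta)\,d\eta
\end{equation*}
is independent of $\theta$, and $\delta:=\|\phi\|_\infty+\|\tilde\phi\|_\infty$ is still $O(\varepsilon)$. We show that $\delta=0$.

In \eqref{eq:diff} we have $w=c+O(\varepsilon)$ and $e^{i\Theta}-1=i\Theta+O(\delta^2)$. Therefore
\begin{equation*}
X_2-X_1=ic\int\Theta\,d\eta+O(\varepsilon\delta).
\end{equation*}
In particular $X_2-X_1=O(\delta)$. Since $k\le\varepsilon$, \eqref{eq:kappa} and \eqref{eq:ImX} now give
\begin{equation*}
\tilde\phi=\phi+O(\varepsilon\delta),\qquad(\re c)\int\Theta\,d\eta=O(\varepsilon\delta).
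\end{equation*}
As $\re c\ne0$, it follows that
\begin{equation}\label{eq:phi}
\phi(\theta,\omega)=\mu+\int\phi(\eta,\omega)\,d\eta+O(\varepsilon\delta).
\end{equation}

In the first case of the lemma, $F_1(\omega,\omega)$ and $F_2(\omega,\omega)$ have the same modulus, the same imaginary part, and real parts of the same sign. Thus $\phi(\omega,\omega)=0$. The main term in \eqref{eq:phi} does not depend on $\theta$, and taking $\theta=\omega$ shows that it is $O(\varepsilon\delta)$. In the second case, $\chi$ is constant and \eqref{eq:phi} reads $\phi=2\mu+O(\varepsilon\delta)$. Averaging gives $\mu=O(\varepsilon\delta)$. In both cases $\delta=O(\varepsilon\delta)$, so $\delta=0$ if $\varepsilon$ is small enough.
\end{proof}

\begin{lemma}\label{lem:conj}
Under the assumptions of Proposition \ref{prop:same}, the relation $F_1\sim-\overline{F_2}$ cannot hold for all small $k>0$.
\end{lemma}

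\begin{proof}
Suppose that it does, and let $q_3:=\bar q_2$. Taking $n=1$ in \eqref{eq:cyclic} and continuing analytically in $k$, we obtain
\begin{equation}\label{eq:forward}
f_1(k;\omega,\omega)=-\overline{f_2(k;\omega,\omega)}=-f_3(-k;\omega,\omega)
\end{equation}
for all real $k$ that are not poles. Letting $k\to+\infty$ gives $\int q_1=-\int q_3$, by Proposition \ref{prop:basic} (ii).

Fredholm's series expresses $\det(I+2ikF)$ in terms of the products \eqref{eq:cyclic}. Hence $\det(I+2ikF_1)$ is the complex conjugate of $\det(I+2ikF_2)$ for small $k>0$. In \eqref{eq:det} the exponential factors cancel, and we find
\begin{equation*}
\frac{D_1(-k)}{D_1(k)}=\frac{D_3(k)}{D_3(-k)} .
\end{equation*}
Thus $D_1D_3$ is even. By Proposition \ref{prop:basic} (iv), it extends to a bounded entire function, which tends to $1$ at $i\infty$. So $D_1D_3\equiv1$, and both $1/D_1$ and $1/D_3$ are bounded in $\im k\ge0$.

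By Proposition \ref{prop:basic} (iv) again, $f_1(k;\omega,\omega)$ and $f_3(k;\omega,\omega)$ are then holomorphic and bounded in $\im k\ge0$. By \eqref{eq:forward}, $f_1(k;\omega,\omega)$ is a bounded entire function, so it equals $c_1$ for all $k$ and $\omega$. The left side of \eqref{eq:U} therefore vanishes on the diagonal, whereas the right side is $2ikc_1^2+O(k^2)$. This contradicts $c_1\neq0$.
\end{proof}

\begin{lemma}\label{lem:triple}
Under the assumptions of Proposition \ref{prop:same}, suppose that $F_1\sim F_2$ for all small $k>0$. Then $q_2$ is a translate of $q_1$.
\end{lemma}

\begin{proof}
By analyticity, $F_1\sim F_2$ for all $k>0$. Let $\xi,\xi'\in\R^3$ be linearly independent. For every large $k$, there are points $p_1,p_2,p_3$ on the sphere of radius $k$ such that $p_1-p_2=\xi$ and $p_2-p_3=\xi'$. We evaluate the moduli and the products \eqref{eq:cyclic} at these points and let $k\to\infty$. By Proposition \ref{prop:basic} (ii), the quantities
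\begin{equation*}
|\hat q(\xi)|,\qquad\hat q(\xi)\hat q(-\xi),\qquad\hat q(\xi)\hat q(\xi')\hat q(-\xi-\xi')
\end{equation*}
are the same for $q_1$ and $q_2$. The function $\hat q_1$ is real-analytic and not identically zero, so $r:=\hat q_2/\hat q_1$ is defined almost everywhere. It satisfies $|r|=1$ and $r(\xi+\xi')=r(\xi)r(\xi')$ almost everywhere. Choose $g\in C_c(\R^3)$ with $\int rg=1$. Then $r(\xi)=\int r(\xi+\xi')g(\xi')\,d\xi'$ almost everywhere, so $r$ agrees almost everywhere with a continuous character $e^{-iy\cdot\xi}$, $y\in\R^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:same} applies. If $W_1=0$, then $W_2=0$, and the total cross sections agree because they are integrals of the differential ones. Hence, in every case of the theorem, either both potentials are radial, or $\im f_1(k;\omega,\omega)=\im f_2(k;\omega,\omega)$ for all $k>0$ and all $\omega$, by \eqref{eq:optical} and analyticity.

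As $k\to0$, the kernels $F_j$ and $\tilde F_j$ converge uniformly to $c_j$. If $c_2=-\bar c_1$, Lemma \ref{lem:phase} applies, for small $k>0$, to the first pair and the conjugate of the second. It gives $F_1\sim-\overline{F_2}$, which Lemma \ref{lem:conj} excludes. So $c_2=c_1$. Lemma \ref{lem:phase} then gives $F_1\sim F_2$ for small $k>0$, and Lemma \ref{lem:triple} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:elastic} (i)}\label{subsec:generic}

Without the total cross section, \eqref{eq:phi} leaves one function on the sphere undetermined. We determine it from the higher order terms of the low energy expansion.

Let $\mathcal A$ be the ring of formal power series in $k$ and in three vector variables $p,s,p'$, modulo the relations $p^2=s^2=p'^2=k^2$. Every polynomial in $p$ is uniquely a sum of terms $(p^2)^jh(p)$ with $h$ harmonic. Hence every $g\in\mathcal A$ has a unique expansion
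\begin{equation*}
g=\sum_{j\ge0}k^jg_j,
\end{equation*}
where the formal series $g_j$ are harmonic in each vector variable. We let $\ord g$ be the least $j$ such that $g_j\neq0$. We record some consequences.

The element $k$ is not a zero divisor. The substitution $(p,s,p')=(k\theta,k\eta,k\omega)$ maps $\mathcal A$ injectively into the formal series in $k$ whose coefficients are functions on $(S^2)^3$. So an identity between convergent series holds in $\mathcal A$ if and only if it holds for small real $k$ and all directions. Complex conjugation acts on the coefficients, which defines $\re$, $\im$ and $|\cdot|^2$ in $\mathcal A$. The quotient $\mathcal A_0:=\mathcal A/k\mathcal A$ is an integral domain, because its defining relations are homogeneous and generate a prime ideal of the polynomial ring. The average $\int d\eta$ extracts the terms of harmonic degree $0$ in $s$. It does not decrease the order, and modulo $k$ it is the evaluation at $s=0$.

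If $0$ is regular for $q$, the Taylor series of $A(\pm k;p,p')$ define elements $F,\tilde F$ of $\mathcal A$ which satisfy \eqref{eq:U}. Modulo $k$, both are equal to $A^0(p,p'):=A(0;p,p')$. Their constant term is $c=-a$. If $c\ne0$, they are invertible, and we define
\begin{equation*}
K(p,s):=\re\frac{A^0(p,s)A^0(s,0)}{A^0(p,0)}=\sum_{e,d\ge0}K_{e,d}(p,s)\in\mathcal A_0,
\end{equation*}
where $K_{e,d}$ is harmonic and homogeneous of degree $e$ in $p$ and $d$ in $s$. Note that $K(p,0)=\re c$. For $L\ge1$, let $K_L$ be the operator with kernel $\sum_{1\le e,d\le L}K_{e,d}(\theta,\eta)$ on the space of spherical harmonics of degrees $1,\dots,L$. We set
\begin{equation*}
\mathcal G:=\big\{q\in\mathcal Q_\gamma,\ W\neq0,\ \re a\neq0,\ \det K_L\neq0\text{ for all }L\ge1\big\}.
\end{equation*}

\begin{lemma}\label{lem:formal}
Let $q_1\in\mathcal G$. Let $F_2(p,p')$ and $\tilde F_2(p,p')$ be elements of $\mathcal A$ with constant term $c=-a_1$, satisfying \eqref{eq:U}, $|F_2|^2=|F_1|^2$ and $|\tilde F_2|^2=|\tilde F_1|^2$. Then $F_2=e^{i\chi(p)-i\chi(p')}F_1$ for some real $\chi(p)\in\mathcal A$ without constant term.
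\end{lemma}

\begin{proof}
Write $F_2=e^{i\phi}F_1$ and $\tilde F_2=e^{i\tilde\phi}\tilde F_1$, with $\phi,\tilde\phi\in\mathcal A$ real and without constant term. The identities \eqref{eq:ImX}--\eqref{eq:diff} hold in $\mathcal A$. After a formal gauge transformation, we may assume that
\begin{equation*}
\phi=v(p)+\varphi(p,p'),\qquad v=\sum_{j,d\ge0}k^jv_{j,d},\qquad\varphi=\sum_{j\ge0}k^j\varphi_j,
\end{equation*}
where $v_{j,d}$ is a real harmonic polynomial, homogeneous of degree $d$, $v_{0,0}=0$, and the harmonic series $\varphi_j$ satisfy $\varphi_j(p,0)=\varphi_j(0,p')=0$. Let
\begin{equation*}
N:=\min\{j+2d,\ v_{j,d}\neq0\}\ge1,\qquad M:=\min(N,\ord\varphi).
\end{equation*}
We must show that $M=\infty$. Suppose that $M$ is finite. With $\kappa:=\tilde\phi-\phi$, we have
\begin{equation*}
\Theta=v(s)+\Theta',\qquad\Theta':=\varphi(p,s)+\varphi(s,p')-\varphi(p,p')+\kappa(s,p').
\end{equation*}
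Let $E(z):=(e^{iz}-1)/(iz)=1+iz/2+\cdots$. Then \eqref{eq:diff} becomes
\begin{equation*}
X_2-X_1=i\int v(s)\,wE(v(s))\,d\eta+i\int\Theta'\,we^{iv(s)}E(\Theta')\,d\eta=:\mathrm{(I)}+\mathrm{(II)}.
\end{equation*}

\smallskip\noindent\textbf{Step 1.} We compute (I) when $N$ is finite; otherwise it vanishes. For $g\in\mathcal A$, let $g^{(d)}$ be the component of $g_0$ of degree $d$ in $s$. By the orthogonality of spherical harmonics,
\begin{equation*}
\int v(s)g\,d\eta=k^N\mathcal Lg\mod k^{N+1},\qquad\mathcal Lg:=\sum_{0\le d\le N/2}\int v_{N-2d,d}(\eta)\,g^{(d)}(\eta)\,d\eta .
\end{equation*}
Modulo $k$, the series $v(s)$ has no term of degree less than $N/2$. So, modulo $k$ and terms of degree greater than $N/2$ in $s$, we have $wE(v)=w+\frac i2v_{0,N/2}(s)\,w|_{s=0}$, with $v_{0,N/2}:=0$ if $N$ is odd. Therefore
\begin{equation}\label{eq:I}
\mathrm{(I)}=k^N\big(i\mathcal Lw-\beta\,w|_{k=0,\,s=0}\big)\mod k^{N+1},\qquad\beta:=\frac12\int v_{0,N/2}(\eta)^2d\eta .
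\end{equation}

\smallskip\noindent\textbf{Step 2.} We turn to (II). By Step 1, $\ord(X_2-X_1)\ge\min(M,\ord\kappa)$, while \eqref{eq:kappa} shows that $\ord\kappa=1+\ord(X_2-X_1)$. Hence $\ord(X_2-X_1)\ge M$ and $\ord\kappa>M$. By \eqref{eq:ImX},
\begin{equation}\label{eq:ordIm}
\ord\im(X_2-X_1)>M .
\end{equation}
Moreover, $\Theta'$ is divisible by $k^M$, and the value of $k^{-M}\Theta'$ at $k=0$, $s=0$ is $-\varphi_M(p,p')$. Thus
\begin{equation}\label{eq:II}
\mathrm{(II)}=-ik^M\varphi_M\,U\mod k^{M+1},
\end{equation}
where $U\in\mathcal A_0$ has constant term $c$.

\smallskip\noindent\textbf{Step 3.} If $M<N$, then \eqref{eq:ordIm} and \eqref{eq:II} give $\varphi_M\re U=0$ in $\mathcal A_0$. Since $\re c\neq0$, the element $\re U$ is invertible, so $\varphi_M=0$. This contradicts $\ord\varphi=M$.

If $M=N$, we insert \eqref{eq:I} and \eqref{eq:II} into \eqref{eq:ordIm} and set $p'=0$ in the coefficient of $k^N$. The contribution of (II) disappears. At $k=0$ and $p'=0$, we have $\re w=K$ and $w|_{s=0}=c$. We obtain
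\begin{equation}\label{eq:LK}
\mathcal LK=\beta\im c .
\end{equation}
The right side is independent of $p$, and $K_{e,0}=0$ for $e\ge1$. So the components of \eqref{eq:LK} of degrees $1,\dots,N$ in $p$ state that $K_N$ annihilates $\sum_{1\le d\le N/2}v_{N-2d,d}$. Since $K_N$ is invertible, $v_{N-2d,d}=0$ for $d\ge1$. In particular $\beta=0$, and \eqref{eq:LK} reduces to $v_{N,0}\re c=0$. This contradicts the definition of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elastic} {\rm(i)}]
Let $q_1\in\mathcal G$ and let $q_2$ have the same differential cross section. By Propositions \ref{prop:same} and \ref{prop:zero}, $W_2\neq0$ and $0$ is regular for $q_2$, so $F_2,\tilde F_2\in\mathcal A$. We apply Lemma \ref{lem:formal} to this pair if $c_2=c_1$, and to its conjugate if $c_2=-\bar c_1$. The formal series $\chi$ drops out of the products \eqref{eq:cyclic}, and these products are analytic near $k=0$. Hence, for all small $k>0$, we have $F_1\sim F_2$ in the first case and $F_1\sim-\overline{F_2}$ in the second. By Lemmas \ref{lem:conj} and \ref{lem:triple}, $q_2$ is a translate of $q_1$.

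It remains to see that $\mathcal G$ is a dense $G_\delta$. The subset $\mathcal Q_\gamma^+$ defined by $W\ne0$ is convex, and it is open and dense in $\mathcal Q_\gamma$. By Proposition \ref{prop:zero} (i), the functions $\re a$ and $\det K_L$ are continuous on $\mathcal Q_\gamma^+$ and real-analytic along its segments. So each of them is non-zero on a dense open subset as soon as it is non-zero at one point.

Take $q=\epsilon(1-i)e^{-\gamma|x|}$ with $\epsilon>0$. Then $\re a\neq0$ by Proposition \ref{prop:zero} (ii). By rotation invariance, $A^0(p,0)=c$ in $\mathcal A_0$, so $K=\re A^0$. The Fourier transform of $e^{-\gamma|x|}$ is $8\pi\gamma(\gamma^2+\xi^2)^{-2}$, and $(p-s)^2=-2p\cdot s$ in $\mathcal A_0$. Hence, coefficient by coefficient,
\begin{equation*}
K(p,s)=-\frac{2\epsilon\gamma}{(\gamma^2-2p\cdot s)^2}+O(\epsilon^2).
\end{equation*}
Every power $(p\cdot s)^d$ occurs in the main term, and its harmonic representative is a non-zero multiple of the kernel of the projection onto the spherical harmonics of degree $d$. So, for each $L$, $K_L$ is invertible if $\epsilon$ is small. Baire's theorem concludes the proof.
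\end{proof}

\subsection{Proof of Theorem \ref{thm:elastic} (ii)}

For compactly supported targets the amplitude is entire in the momenta, and this restricts the possible gauge factors. For $k\ge0$, let $\Sigma_k:=\{p\in\C^3,\ p^2=k^2\}$. The case $k>0$ of the next lemma will be used for obstacles.

\begin{lemma}\label{lem:exp}
Let $Y$ be a set, and let $g_1,g_2:\C^3\times Y\to\C$ be entire and of exponential type in the first variable. Suppose that, for every $p\in\Sigma_k$, the functions $g_1(p,\cdot)$ and $g_2(p,\cdot)$ are not identically zero and $g_2(p,\cdot)=\alpha(p)g_1(p,\cdot)$. Then $\alpha(p)=Ce^{-ip\cdot y}$ for some $C\in\C$ and $y\in\C^3$.
\end{lemma}

\begin{proof}
The function $\alpha$ has no zeros. Near each point of $\Sigma_k$, it is the restriction of a holomorphic function $g_2(\cdot,z)/g_1(\cdot,z)$, for a suitable $z\in Y$. Since $\Sigma_k$ is simply connected, $\alpha=e^\chi$ with $\chi$ continuous. On a complex line contained in $\Sigma_k$, $\alpha$ is an entire quotient of two functions of exponential type, and hence it is of exponential type. By Hadamard's theorem, $\chi$ is affine on this line.

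If $k=0$, every $p\in\Sigma_0$ lies on such a line through the origin. So $\chi(p)=\chi(0)+p\cdot\nabla\chi(0)$, where the gradient is that of a local holomorphic extension.

If $k>0$, we may assume that $k=1$. For $\theta\in S^2$ and a complex vector $n$ with $n\cdot\theta=0$ and $n^2=0$, the line $\theta+\C n$ lies in $\Sigma_1$. Therefore the Hessian of $\chi|_{S^2}$ vanishes on $(n,n)$, which means that it equals $\frac12\Delta_{S^2}\chi$ times the metric. Taking the divergence, we find that $\Delta_{S^2}\chi+2\chi$ is constant. Thus $\chi$ is affine on $S^2$, and by analyticity on $\Sigma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elastic} {\rm(ii)}]
For a potential with $W\neq0$, the image of $X$ in $\mathcal A_0$ is
\begin{equation*}
X^0(p,p')=\frac{A^0(p,0)A^0(0,p')}{A^0(p,p')},
\end{equation*}
with constant term $-a$. Let $q_2$ have the same differential cross section as $q_1$. Then $W_2\neq0$, by Propositions \ref{prop:zero} and \ref{prop:same}. We have $|A_1^0|^2=|A_2^0|^2$, hence $|X_1^0|^2=|X_2^0|^2$, and \eqref{eq:ImX} gives $\im X_1^0=\im X_2^0$. Since $\mathcal A_0$ is an integral domain,
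\begin{equation*}
X_2^0=X_1^0\qquad\text{or}\qquad X_2^0=-\overline{X_1^0}.
\end{equation*}
It is therefore enough to prove that two compactly supported absorbing potentials with the same differential cross section and the same $X^0$ are translates of each other. We call them $q_1$ and $q_2$ again.

\smallskip\noindent\textbf{Step 1.} The functions $A_j^0$ are entire and of exponential type. The equality $X_1^0=X_2^0$ means that, on $\Sigma_0\times\Sigma_0$,
\begin{equation}\label{eq:rankone}
A_1^0(p,0)\,g_2(p,p')=A_2^0(p,0)\,g_1(p,p'),
\end{equation}
where $g_1(p,p'):=A_1^0(p,p')A_2^0(0,p')$ and $g_2(p,p'):=A_2^0(p,p')A_1^0(0,p')$. By Proposition \ref{prop:zero} (i), none of the functions $A_j^0(p,\cdot)$, $p\in\Sigma_0$, vanishes identically on $\Sigma_0$. As $\Sigma_0\setminus\{0\}$ is a connected manifold, the same is true of $g_j(p,\cdot)$. By \eqref{eq:rankone}, $g_1(p,\cdot)$ and $g_2(p,\cdot)$ are proportional for a dense set of $p\in\Sigma_0$, and hence for all of them. Lemma \ref{lem:exp}, with $Y=\Sigma_0$, gives
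\begin{equation*}
A_2^0(p,0)=e^{-ip\cdot y}A_1^0(p,0).
\end{equation*}
Here $C=1$ because $a_1=a_2$, and $y$ is real because $|A_1^0|^2=|A_2^0|^2$ in $\mathcal A_0$. The symmetry of $t(0)$ gives $A^0(0,p')=A^0(-p',0)$. Inserting this into \eqref{eq:rankone}, we get $A_2^0=e^{-i(p-p')\cdot y}A_1^0$ on $\Sigma_0\times\Sigma_0$. After translating $q_1$, we may assume that $y=0$.

\smallskip\noindent\textbf{Step 2.} Let $B$ be an open ball containing both supports. The functions $(p\cdot x)^n$, $p\in\Sigma_0$, span the harmonic polynomials, and these approximate every harmonic function in $B$ locally uniformly. Hence the symmetric forms $(\rho h',t_j(0)\rho h)$, $j=1,2$, agree on all functions $h,h'$ harmonic in $B$.

Let $\psi_j\in H^1(B)$ solve $(-\Delta+q_j)\psi_j=0$. Then $h_j:=\psi_j+G_0q_j\psi_j$ is harmonic in $B$, and $q_j\psi_j=\rho t_j(0)\rho h_j$. By the symmetry of $G_0$,
\begin{equation*}
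\int_B(q_1-q_2)\psi_1\psi_2=(h_2,q_1\psi_1)-(h_1,q_2\psi_2)=0 .
\end{equation*}
For bounded complex potentials in dimension three, the products $\psi_1\psi_2$ of such solutions span a dense subspace of $L^1(B)$. This is the theorem of Sylvester and Uhlmann \cite{SU}; see \cite[Chapter 5]{Is} for bounded potentials. Thus $q_1=q_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstacle}}

We use the following classical facts about obstacles \cite{CK,DZ}. The amplitude is real-analytic on $(0,\infty)\times S^2\times S^2$, and $I+2ikf$ is unitary. An outgoing solution with zero far field vanishes outside the obstacle. Finally, the amplitude at one $k>0$, for all pairs of directions, determines the obstacle \cite[Theorem 5.1]{CK}. We also need a low frequency estimate which is uniform in the obstacle.

\begin{lemma}\label{lem:cap}
There are absolute constants $k_0,C>0$ such that, for every obstacle $O$ contained in the closed unit ball, there is $a\in(0,C]$ with $\|f(k)+a\|_\infty\le Cka$ for $0<k\le k_0$.
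\end{lemma}

\begin{proof}
We work in $\dot H^1(\R^3)$, with norm $\|v\|=\|\nabla v\|_{L^2}$. Let $\mathcal E$ be the orthogonal complement of the functions vanishing on $O$, and let $P$ be the orthogonal projection onto $\mathcal E$. Then $Pv=v$ on $O$, and $Pv$ depends only on $v|_O$. For $v\in\mathcal E$, the distribution $\Delta v$ is supported in $\overline O$ and $v=-G_0\Delta v$.

Fix a real $\zeta\in C_c^\infty(\R^3)$ equal to $1$ near the closed unit ball. Let $v_0:=P\zeta$ and $a:=\|v_0\|^2/4\pi$, so that $0<a\le C$. Since $v_0=1$ on $O$, Sobolev's inequality gives, for real $p$ with $|p|=k\le1$,
\begin{equation}\label{eq:cap}
\|P\zeta e_p-v_0\|\le\|\zeta(e_p-1)v_0\|\le Ck\|v_0\| .
\end{equation}
The family $\zeta G_k\zeta:H^{-1}\to H^1$ is entire. Hence the operator $T:=-P\zeta(G_k-G_0)\zeta\Delta$ on $\mathcal E$ has norm at most $Ck$. For small $k$, let $v:=(I+T)^{-1}P\zeta e_{k\omega}$. Then $G_k\Delta v$ is outgoing and equals $-e_{k\omega}$ on $O$, so it is the scattered wave. Its far field is
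\begin{equation*}
f(k;\theta,\omega)=\frac1{4\pi}(\zeta e_{-k\theta},\Delta v)=-\frac1{4\pi}\int\nabla v\cdot\nabla P\zeta e_{-k\theta}.
\end{equation*}
The result follows from \eqref{eq:cap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstacle}]
By analyticity, (ii) implies (i). In case (i), after a dilation and two translations, we may assume that $O_1$ and $O_2$ lie in the closed unit ball and that $k\le\varepsilon_0$. By Lemma \ref{lem:cap}, $a_2/a_1=1+O(k)$. Set
\begin{equation*}
F_j(\theta,\omega):=a_1^{-1}f_j(k;\theta,\omega),\qquad\tilde F_j(\theta,\omega):=\overline{F_j(\omega,\theta)}.
\end{equation*}
These kernels are equal to $-1+O(k)$, and their moduli do not depend on $j$. Unitarity is the relation \eqref{eq:U} with $ka_1$ in place of $k$. On the diagonal it gives $\im F_j(\omega,\omega)=ka_1\int|F_j(\omega,\eta)|^2d\eta$, which does not depend on $j$ either. If the absolute constant $\varepsilon_0$ is small enough, Lemma \ref{lem:phase} with $c=-1$ yields
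\begin{equation}\label{eq:gauge}
f_2(k;\theta,\omega)=e^{i\chi(\theta)-i\chi(\omega)}f_1(k;\theta,\omega),
\end{equation}
with $\chi$ real.

For $p\in\C^3$, let $\Phi_j(p,\theta)$ be the far field of the outgoing solution equal to $-e_p$ on $\partial O_j$. It is entire and of exponential type in $p$. Since $e_p$ does not vanish on $\partial O_j$, the function $\Phi_j(p,\cdot)$ is never identically zero. By \eqref{eq:gauge}, the functions
\begin{equation*}
g_1(p,\cdot):=e^{i\chi}\Phi_1(p,\cdot),\qquad g_2(p,\cdot):=\Phi_2(p,\cdot)
\end{equation*}
are proportional for $p\in kS^2$, and hence for all $p\in\Sigma_k$ by analytic continuation of the $2\times2$ minors. Lemma \ref{lem:exp} gives $e^{-i\chi(\omega)}=Ce^{-ik\omega\cdot y}$, and $y$ is real because $\chi$ is. By \eqref{eq:gauge}, $f_2$ is the amplitude of $O_1-y$. Therefore $O_2=O_1-y$.
\end{proof}

\end{document}
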